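\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}{\noindent{\sc Proof:}}{\hfill$\Box$\medskip}
\newcommand\E{\mathop{\mathbb E}}
\renewcommand\P{\mathop{\mathbb P}}
\newcommand\pE{\tilde{\mathbb E}}
\newcommand\eps{\varepsilon}
\newcommand\sd{\mathbin{\triangle}}
\newcommand\IN{\mathrm{in}}
\newcommand\OUT{\mathrm{out}}

\title{\bf Is Minimum Bisection as Easy to Approximate\\ as Sparsest Cut?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
In the {\em minimum bisection} problem we are given a graph on $n$ vertices and a number $k$, usually $n/2$, and we want the cheapest cut with exactly $k$ vertices on one side. The best known approximation ratio is R\"acke's $O(\log n)$. For uniform sparsest cut, where the size is not prescribed, the ratio is $O(\sqrt{\log n})$. Is the difference inherent?

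We show that it disappears in subexponential time. For every fixed $\delta>0$, minimum bisection has an $O(\sqrt{\log n/\delta})$-approximation in time $2^{n^\delta}$, with no violation of the size constraint. Any asymptotically better ratio would improve the Arora--Rao--Vazirani bound for sparsest cut in the same time.

The algorithm applies Cheeger-type rounding, with respect to an arbitrary vertex measure, to a conditioned semidefinite relaxation. An argument from additive combinatorics replaces the exact size constraint by logarithmically many approximate linear constraints. We satisfy these by combining many cuts of very small capacity.
\end{abstract}

\section{Introduction}

Let $G$ be an undirected graph on a set $V$ of $n$ vertices, with nonnegative capacities. Write $\partial S$ for the capacity of the edges leaving $S$. The {\em minimum bisection} problem, with a prescribed size $k$, is to compute
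\[ opt := \min_{|S|=k}\partial S .\]
If the size is left free and we minimize $\partial S/(|S|\,|V\setminus S|)$, we get the {\em uniform sparsest cut} problem. An algorithm for the first problem gives the same ratio for the second, by trying every $k$.

Arora, Rao and Vazirani \cite{ARV} approximate uniform sparsest cut within $O(\sqrt{\log n})$. Trevisan \cite{Tre} replaces the counting measure by an arbitrary measure on the vertices, and shows that the Goemans--Linial relaxation gives {\em Cheeger-type} approximation, that is, normalized sparsity $O(\sqrt\eps)$ when the optimum is $\eps$. His proof passes from squared Euclidean distances to Euclidean distances by Cauchy--Schwarz. These methods control the size of a cut only approximately. The same holds for the algorithm of Bansal et al.\ \cite{BFK} for small sets, which has ratio $O(\sqrt{\log n\log(n/k)})$ and misses the size by a constant factor.

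With the exact size, Feige and Krauthgamer \cite{FK} obtain the ratio $O(\log^{1.5}n)$ and R\"acke \cite{Rac} obtains $O(\log n)$. R\"acke's method approximates the graph by trees, which loses a logarithmic factor already on grids. We know of no published improvement for general graphs, even in time $2^{n^{0.99}}$. On the negative side, recent preprints show that uniform sparsest cut is NP-hard to approximate within any constant \cite{OAa}, and that the Goemans--Linial relaxation has gap $(\log n)^{1/2-o(1)}$ for it \cite{OAb}.

This leaves a basic question: {\em can the ratio of Arora, Rao and Vazirani be achieved with the size prescribed exactly?}

\paragraph{Positive Result.} It can, in subexponential time.

\begin{theorem}\label{main}
There are a constant $C$ and a randomized algorithm with the following guarantee. Given $G$, $k$, and a number $s$ with $C\log\log n\le s\le\log n$, it finds with high probability a set $S$ such that
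\[ |S|=k \qquad\text{and}\qquad \partial S\le O\!\left(\frac{\log n}{\sqrt s}\right)\cdot opt .\]
The running time is $\exp(e^{O(s)})$ times a polynomial in the input length. In particular, for every fixed $\delta\in(0,1)$, the ratio $O(\sqrt{\log n/\delta})$ is achievable in time $2^{n^\delta}$ times a polynomial.
\end{theorem}

Trying all sizes gives the same ratio for small-set expansion, again without relaxing the size. It also follows that neither problem is NP-hard to approximate within $\omega(\sqrt{\log n})$, even under quasi-polynomial reductions, unless NP has randomized algorithms of running time $2^{n^\delta}$ for every $\delta>0$.

We do not achieve this ratio in polynomial time, and we do not improve the ratio for sparsest cut. A conjecture of Steurer that would have given such an improvement in subexponential time was recently refuted \cite{EO}.

\paragraph{Outline of the Proof.} Section~\ref{sec:round} proves a dichotomy for small sets: either we approximate their expansion within a constant, or we find a much smaller set at a loss of $O(\log n/\sqrt s)$. It combines conditioning \cite{BRS,GS,BKS}, the random walk argument of Arora, Barak and Steurer \cite{ABS}, and Cheeger-type rounding. This is the only step that takes more than quasi-polynomial time.

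Section~\ref{sec:exact} sets aside a small part of the graph as a reservoir for correcting the size. The errors that the reservoir can correct include a Bohr set. We lift the characters defining this set to real linear functions, which then have to be matched only approximately.

Section~\ref{sec:solve} matches these functions by flipping a random family of sets of tiny boundary, chosen by a linear program. Section~\ref{sec:oracle} supplies the separation routine. The difficulty there is that the functions have coefficients of both signs, which may cancel inside the unknown optimum at many scales. We remove the cancellations by random contractions whose losses telescope.

\section{Relaxations and Sparsifiers}

We write $c(A,B)$ for the capacity between $A$ and $B$. For $A\subseteq W$ we put $\partial_WA=c(A,W\setminus A)$. A subscript that names a graph means the boundary in that graph. A measure assigns nonnegative weights to vertices, and a signed measure assigns real weights. All graphs have $O(n)$ vertices, $n$ is large, and
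\[ q:=e^s,\qquad \alpha:=\frac{\log n}{\sqrt s}\ge\sqrt{\log n}. \]
By the choice of $C$, the number $q$ exceeds every polylogarithmic quantity used below.

To {\em guess} an object means to try all possibilities. We return the cheapest set of size $k$ found on any branch, so only the branch with correct guesses needs analysis. We ignore numerical errors in convex programming and in linear algebra, which can be made negligible.

\subsection*{The Lasserre Relaxation}

Given satisfiable constraints of bounded degree on variables $x_u\in\{0,1\}$, the Lasserre relaxation of degree $O(r)$ yields a pseudo-expectation $\pE$ in time $n^{O(r)}$. We use the following standard facts (see \cite{BRS,BKS}).
\begin{itemize}
\item On any $r$ variables, $\pE$ agrees with a true distribution. In particular, $d(u,w)=\pE(x_u-x_w)^2$ is a semimetric.
\item The covariance matrix is positive semidefinite.
\item After conditioning at most $r$ variables to be $1$, the constraints, the semimetric property and positive semidefiniteness still hold.
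\end{itemize}

\subsection*{Tree Cut Sparsifiers}

\begin{lemma}[R\"acke and Shah \cite{RS}]\label{tree}
In polynomial time one can construct a capacitated rooted tree $T$ with leaf set $V$, with $O(n)$ nodes and height $h=O(\log n)$, such that:
\begin{itemize}
\item $\partial_G(X\cap V)\le\partial_TX$ for every set $X$ of nodes;
\item every $S\subseteq V$ equals $X\cap V$ for some $X$ with $\partial_TX\le B\,\partial_GS$, where $B=(\log n)^{O(1)}$.
\end{itemize}
\end{lemma}

The factor $B$ will affect only our running time.

\section{Rounding the Semidefinite Program}\label{sec:round}

For a measure $\pi$, let $\phi_M$ be the minimum of $\partial Y/\pi(Y)$ over the sets with $0<\pi(Y)\le M$.

\begin{theorem}\label{dich}
Given a graph, a measure $\pi$ and a number $M$ for which $\phi_M$ is defined, one can find in time $\exp(e^{O(s)})$ a set $X$ of positive measure that satisfies one of the following:
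\begin{itemize}
\item[(a)] $\pi(X)\le 4M/3$ and $\partial X\le O(\phi_M)\,\pi(X)$;
\item[(b)] $\pi(X)\le M/q$ and $\partial X\le O(\alpha\phi_M)\,\pi(X)$.
\end{itemize}
\end{theorem}

Constant factors in the number of vertices do not matter, so in this section we assume that there are at most $n$.

\subsection{Technical Preliminaries}

A Euclidean embedding turns Cheeger-type bounds into multiplicative ones, as in \cite{OT}. We need a form of the embedding of \cite{ARV} that stays close to the given vectors. Gaussian maxima like the ones below also appear in the chaining proof of that result (see \cite{Rot}).

\begin{lemma}\label{lip}
Let $d$ be a semimetric on at most $n$ points, and let $\|v_u-v_w\|^2\le d(u,w)$ for all $u,w$. One can compute vectors $f_u$ with
\[ \|f_u-v_u\|\le\tfrac1{10},\qquad \|f_u-f_w\|\le\Lambda\, d(u,w),\qquad \Lambda=O(\sqrt{\log n}).\]
\end{lemma}

\begin{proof}
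The conditions are convex, so it suffices to prove existence. For a standard Gaussian vector $g$ define
\[ F_u(g)=\max_w\,\big(\langle g,v_w\rangle-\Lambda d(u,w)\big),\qquad f_u=\E[gF_u(g)].\]
We have $|F_u-F_w|\le\Lambda d(u,w)$. Taking inner products with unit vectors gives the Lipschitz bound.

Let $w^*$ attain the maximum. Gaussian integration by parts gives $f_u=\E v_{w^*}$. Since $w^*$ does at least as well as $u$,
\[ \langle g,v_{w^*}-v_u\rangle\ge\Lambda d(u,w^*)\ge\Lambda\|v_{w^*}-v_u\|^2 .\]
So $\Lambda\|v_{w^*}-v_u\|$ is at most the maximum of $0$ and of fewer than $n$ standard Gaussians. The expectation of this maximum is at most $\sqrt{2\ln n}$. Take $\Lambda=20\sqrt{\ln n}$.
\end{proof}

The next lemma adapts the argument of \cite{ABS} to an arbitrary measure and to edges of different lengths.

\begin{lemma}\label{heat}
Let $\pi$ be a probability measure on the vertex set $U$ of a graph. Let $d$ and $v$ be as in Lemma~\ref{lip}, with $1\le\|v_u\|^2\le2$. Suppose that $\eps>0$ and
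\[ \sum_ec_ed_e\le\eps,\qquad \sum_{u,w}\pi_u\pi_w|\langle v_u,v_w\rangle|\le\eta .\]
In polynomial time one can find disjoint sets, each of measure $O(q^2\eta)$, whose total measure is at least $1/2$ and whose boundaries add up to $O(\alpha\eps)$.
\end{lemma}

\begin{proof}
Choose positive lengths $\ell_e\ge d_e$ with $\sum c_e\ell_e\le2\eps$, and define
\[ m_u=\pi_u+\frac1n+\frac1{4\eps}\sum_{e\ni u}c_e\ell_e ,\qquad\text{so that } m(U)\le3.\]
We show that every $W$ with $\pi(W)\ge1/2$ contains a nonempty $X$ with $m(X)=O(q^2\eta)$ and $\partial_WX\le O(\alpha\eps)m(X)$. Removing such sets repeatedly proves the lemma.

Let $\mathcal L$ be the operator on $L^2(W,m)$ with quadratic form
\[ \mathcal E(g)=\sum_{e=uw\subseteq W}\frac{c_e}{\ell_e}(g_u-g_w)^2 .\]
Let $r$ be its number of eigenvalues at most $\lambda=200\Lambda^2\eps$. The map $f$ of Lemma~\ref{lip} has $\mathcal E(f)\le2\Lambda^2\eps$. Projecting each coordinate of $f$ on these $r$ eigenfunctions therefore moves $f$ by at most $1/10$ in $L^2(W,m)$. The projected map takes values in a subspace of dimension at most $r$, and it is within $1/5$ of $v$ in $L^2(W,\pi)$.

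It follows that $\sum_{u\in W}\pi_uv_uv_u^T$ has trace at least $1/2-1/25$ on this subspace. Its squared Frobenius norm is at most $2\eta$, and so $r\ge1/(10\eta)$.

Put $t=s/\lambda$ and $g^u=e^{-t\mathcal L}(1_u/m_u)$. These functions are nonnegative and have integral $1$. Moreover
\[ \sum_um_u\|g^u\|^2=\operatorname{tr}e^{-2t\mathcal L}\ge r/q^2 .\]
Hence some $g=g^u$ has $a:=\|g\|^2\ge1/(30q^2\eta)$. Along the heat flow, the squared norm is log-convex, starts at a value at most $n$, and stays at least $1/3$. This gives $\mathcal E(g)\le a\ln(3n)/(2t)$.

The function $p=(g-a/4)_+$ has $\|p\|^2\ge a/2$ and $\mathcal E(p)\le\mathcal E(g)$, and its support has $m$-measure at most $4/a$. By Cauchy--Schwarz,
\[ \sum_{e=uw\subseteq W}c_e|p_u^2-p_w^2|\le\sqrt{\mathcal E(p)\cdot8\eps\|p\|^2}\le\sqrt{\frac{8\eps\ln(3n)}t}\,\|p\|^2=O(\alpha\eps)\|p\|^2 .\]
One of the level sets of $p$ is the required $X$.
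\end{proof}

\subsection{Proof of Theorem \ref{dich}}

Let $Y$ attain $\phi_M$. If $\partial Y=0$, a connected component is a solution. Otherwise, guess a number $b\in[\partial Y,2\partial Y]$ and the largest weight $p$ of a vertex of $Y$. Round $\pi$ down to multiples of $p/(100nq)$. This changes the measure of any set by at most $\pi(Y)/(100q)$, which the constants below absorb. Guess the rounded measure $M_0$ of $Y$.

Let $\eta$ be a small constant times $q^{-3}$, and let $r=O(\eta^{-2}\log n)$. Solve the Lasserre relaxation of
\[ \sum_u\pi_ux_u=M_0,\qquad \sum_{e=uw}c_e(x_u-x_w)^2\le b .\]
The numbers $\pE\prod_{j\le r}(\pi_{u_j}x_{u_j}/M_0)$ form an exchangeable distribution on $r$-tuples of vertices. The entropies $H(u_{j+1}\mid u_1,\dots,u_j)$ lie in $[0,\ln n]$, and their successive differences are the mutual informations $I(u_{j+1};u_{j+2}\mid u_1,\dots,u_j)$. By Pinsker's inequality, some conditioning gives
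\[ \sum_{u,w}\pi_u\pi_w|\operatorname{Cov}(x_u,x_w)|\le\eta M_0^2 .\]
After this conditioning, let $y_u=\pE x_u$ and $d(u,w)=\pE(x_u-x_w)^2$. Let the $v_u$ be Gram vectors of the covariance matrix, so that $\|v_u\|^2=y_u(1-y_u)$. Each of $|y_u-y_w|$, $\|v_u-v_w\|^2$ and $\big|\|v_u\|^2-\|v_w\|^2\big|$ is at most $d(u,w)$.

Suppose that $\sum\pi_u\|v_u\|^2\le M_0/100$. Every set $\{y>\theta\}$ with $\theta\in[1/3,2/3]$ then has measure within $0.03M_0$ of $M_0$. One of these sets has boundary at most $3b$, which gives (a).

Otherwise, let $U_t=\{u:t\le\|v_u\|^2<2t\}$. Then $\int_0^\infty\pi(U_t)\,dt\ge M_0/200$, while
\[ \int_0^\infty\Big(\frac{\partial U_t}{b}+\frac1{tb}\sum_{e\subseteq U_t}c_ed_e+\frac1{t\eta M_0^2}\sum_{u,w\in U_t}\pi_u\pi_w|\langle v_u,v_w\rangle|\Big)dt\le4 .\]
Choose $t$ for which $U=U_t$ has positive measure and the integrand is at most $800\pi(U)/M_0$. Apply Lemma~\ref{heat} to $U$, with $\pi/\pi(U)$, $v/\sqrt t$ and $d/t$. The resulting sets have measure $O(q^2\eta M_0)\le M/(2q)$ each and cover half of the measure of $U$. Their boundaries in the whole graph add up to $O(\alpha b/M_0)\pi(U)$. The best of them satisfies (b). \hfill$\Box$

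\section{From Exact Size to Approximate Linear Constraints}\label{sec:exact}

Consider a rooted forest on a set $N$, and let $T_b$ be the subtree of a node $b$. The {\em top edge} of $b$ joins it to its parent. For a root, it leads to a {\em ground} vertex outside $N$. Given positive capacities $\beta_b$ on the top edges, let $\beta(Y)$ be the capacity cut by $Y\subseteq N$.

A {\em normal instance} with parameters $L,\sigma$ consists of the following.
\begin{itemize}
\item A graph $G$ and two sets $Q,N$ of its vertices.
\item A forest on $N$ of height less than $L$, with all $\beta_b\le\sigma$. Each tree is contained in $Q$ or is disjoint from $Q$. The trees are grouped into {\em classes} $N_i$.
\item At most $L$ signed measures $\mu_j$ on $N$.
\end{itemize}
We require that $\partial_GY\le\beta(Y)$ and $|\mu_j(Y)|\le\beta(Y)$ for all $Y\subseteq N$. We also require that some unknown $D^*\subseteq N$ satisfies, for all $i$ and $j$,
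\begin{equation}\label{promise}
\partial_G(Q\sd D^*)\le3,\qquad \mu_j(D^*)=0,\qquad \beta(D^*)\le L,\qquad \beta(D^*\cap N_i)\le\sigma .
\end{equation}
A {\em solution} is a set $E\subseteq N$ with $\partial_G(Q\sd E)=O(\alpha)$ and $|\mu_j(E)|\le1/L$ for all $j$.

\begin{theorem}\label{reduce}
There is an integer $L=(\log n)^{O(1)}$, with $L\ge\log^2n$, for which the following holds. Using quasi-polynomially many guesses, one can construct a normal instance with $\sigma=L^{-1000}$, any solution of which yields a set of size $k$ and cost $O(\alpha)\cdot opt$.
\end{theorem}

\subsection{Classes}

The case $opt=0$ is a subset-sum problem on the components. Otherwise, guess a scaling for which $1/2<opt\le1$. Cap the capacities at $n$, and round the capacity of every pair up to a positive multiple of $n^{-2}$. The optimum is now at most $2$, and it suffices to find a set of size $k$ and cost $O(\alpha)$.

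Construct the tree $T$ of Lemma~\ref{tree}, and round its capacities up in the same way. Regard its internal nodes as isolated vertices of $G$. Give the leaves weight $1$ and the other nodes weight $0$. The optimum extends to a set $S^*$ of nodes with $\partial_TS^*=O(B)$.

We will fix a parameter $\rho=(\log n)^{-O(1)}$ at the end. The {\em load} of a node is the capacity of the incident edges of $T$ cut by $S^*$. By repeatedly cutting off a lowest overloaded subtree, we get a set $Z$ of $O(B/\rho)$ nodes, including the root, whose removal leaves components of load at most $\rho/2$. List the components in a fixed order, and group consecutive ones into $O(B/\rho)$ classes $V_i$ of load at most $\rho$. Guess $Z$, the set $Z\cap S^*$, the grouping, and the weight of each $S^*\cap V_i$.

Call $Q'\subseteq V_i$ {\em admissible} if it has the guessed weight and $Q'\cup(Z\cap S^*)$ cuts capacity at most $\rho$ among the tree edges incident to $V_i$. No admissible set cuts an edge of capacity above $\rho$. Contract all such edges inside classes, identifying their ends in $G$ as well and adding their weights.

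Choose an admissible $Q_i$ for each class, and let $Q=(Z\cap S^*)\cup\bigcup_iQ_i$. This set has weight $k$. Let $w(v)$ be the weight of $v$, with a minus sign if $v\in Q$, so that $Q\sd Y$ has weight $k+w(Y)$. Define
\[ \mathcal D_i=\{Q_i\sd Q':Q'\text{ admissible}\},\qquad
A_i=\{w(Y):Y\subseteq D\in\mathcal D_i,\ \partial_TY\le4\rho\}.\]
Every $D\in\mathcal D_i$ has $w(D)=0$ and $\partial_TD\le2\rho$. Since $w(D\setminus Y)=-w(Y)$, every element of $\pm A_i$ is the $w$-weight of a subset of $V_i$ with tree boundary at most $6\rho$.

Dynamic programming on $T$ finds the sets $Q_i$ and $A_i$ and these subsets in polynomial time. It also finds a member of $\mathcal D_i$ containing a given node, if there is one.

\subsection{The Reservoir}

Put $m=2n+1$, $d=\lceil\log_2m\rceil$, $\kappa=d^5$, $\eps=\kappa\rho$ and $J=\lceil d/\eps\rceil$. We will have $\eps<1/4$. A sequence is {\em dissociated} if its subset sums are distinct. An element that cannot be appended to a dissociated sequence is a $\{0,\pm1\}$-combination of its terms.

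Perform $d^2J$ rounds. In each round, choose a maximal dissociated sequence whose terms come from the sets $A_i$ of distinct classes that have not been used before. Its subset sums lie in $[-n,n]$, so it has at most $d$ terms. The classes used form the {\em reservoir} $R$, and $\rho|R|\le\rho d^3J\le2/d$.

Let $A=\bigcup_{i\notin R}A_i$. The classes of one round can realize any element of $\pm A$. Thus every sum of at most $d^2J$ elements of $\pm A$ equals $w(F)$ for a set $F$ in the reservoir with $\partial_TF\le6\rho|R|\le1$.

Write $\|x\|$ for the distance from a real number $x$ to the nearest integer, and let
\[ \Theta=\{\theta\in\tfrac1m\mathbb Z/\mathbb Z:\ \|\theta a\|\le\eps\text{ for all }a\in A\}.\]
Let $\theta_1,\theta_2,\dots$ be a maximal dissociated sequence in $\Theta$. It has at most $d$ terms. The next proof is a version of Bogolyubov's argument (see \cite{TV}).

\begin{lemma}\label{absorb}
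Let $r\in[-n,n]$ be an integer with $\|\theta_jr\|\le1/(4d)$ for all $j$. Then $r=w(F)$ for a set $F$ in the reservoir with $\partial_TF\le1$.
\end{lemma}

\begin{proof}
We have $\|\theta r\|\le1/4$ for all $\theta\in\Theta$. Let $A'\subseteq A$ be maximal dissociated modulo $m$. Then $|A'|\le d$, and for each $\theta\notin\Theta$ some $a\in A'$ has $\|\theta a\|>\eps/d$. Let
\[ X=\sum_{a\in A'}\sum_{l=1}^d(U_{a,l}-U'_{a,l})\,a ,\]
where the $U$ and $U'$ are independent and uniform in $\{0,\dots,J-1\}$.

The Fourier coefficients $\hat X(\theta)=\E e^{2\pi i\theta X}$ are nonnegative. Outside $\Theta$ they are at most $4^{-d}\le m^{-2}$, because $|\E e^{2\pi i\theta aU}|\le1/(2J\|\theta a\|)$. Therefore
\[ m\,\P[X\equiv r \bmod m]=\sum_\theta\hat X(\theta)\cos(2\pi\theta r)\ge1-\frac1m>0 .\]
Every value of $X$ is realized in the reservoir, and hence lies in $[-n,n]$. So the congruence is an equality.
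\end{proof}

\subsection{Lifting the Characters}

Let $\mathcal D=\bigcup_{i\notin R}\mathcal D_i$, and let $N$ be the union of its members. Every edge of $T$ incident to $N$ has capacity at most $\rho$: inside a class this follows from the contraction, and an edge to $Z$ is cut by some admissible set. In this subsection, $T_b$ refers to the forest induced on $N$, and $c_b$ is the capacity of the edge of $T$ above $b$.

\begin{lemma}\label{lift}
For $\theta\in\Theta$ one can compute signed measures $\mu,\nu$ on $N$ such that $\mu\equiv\theta w\pmod1$ and
\[ |\mu(Y)|\le\kappa\,\partial_TY+|\nu|(Y)\quad\text{for all }Y\subseteq N,\]
\[ \mu(D)=0\quad\text{and}\quad|\nu|(D)=O(h\eps)\quad\text{for all }D\in\mathcal D .\]
\end{lemma}

\begin{proof}
For each $b$ fix a set $D_b\in\mathcal D$ containing $b$. Working upward, choose $\mu(b)\equiv\theta w(b)$ so that $|\mu(D_b\cap T_b)|\le1/2$. We use the following observation.

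\begin{quote}
$(*)$ Let $D\in\mathcal D$. Take disjoint subtrees $T_{b_1},\dots,T_{b_r}$, and suppose that those of their top edges that have both ends in $D$ have total capacity at most $2\rho$. Let $Y=D\cap\bigcup_jT_{b_j}$. Then $\|\mu(Y)\|\le\eps$. If also $|\mu(D\cap T_{b_j})|\le\eps$ for all $j$, then $|\mu(Y)|\le\eps$.
\end{quote}
The first assertion holds because $\partial_TY\le4\rho$. The second follows by adding the subtrees one at a time, since $2\eps<1-\eps$.

We claim that $|\mu(D\cap T_b)|\le\eps$ for all $D\in\mathcal D$ and all $b$, by induction upward. For $D=D_b$ this follows from $(*)$ and the choice of $\mu(b)$. If $b\notin D$, apply $(*)$ to the children of $b$.

In the remaining case, let $W$ be the component of $b$ in $D\cap D_b\cap T_b$. Let $b_1,\dots,b_r$ be the nodes outside $W$ whose parents are in $W$. Their top edges are cut by $D$ or by $D_b$, so $(*)$ applies to both sets. The two sets agree on $W$, and so $|\mu(D\cap T_b)|\le3\eps$. The first assertion of $(*)$ improves this to $\eps$, which proves the claim.

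Applying $(*)$ to the roots gives $|\mu(D)|\le\eps$. Since $w(D)=0$, the number $\mu(D)$ is an integer, and hence it is zero.

For a flow $f$ on the top edges, put $\operatorname{div}f(b)=f_b-\sum_{b'\text{ child of }b}f_{b'}$. Choose $f$ with $|f_b|\le\kappa c_b$ so as to minimize the $\ell_1$ norm of $\nu=\mu-\operatorname{div}f$. This gives the bound on $|\mu(Y)|$.

Fix $D\in\mathcal D$. The flow $g_b=\mu(D\cap T_b)$ has divergence $\mu1_D$. Call an edge overloaded if $|g_b|>\kappa c_b$. The overloaded edges of a given depth and sign have total capacity at most $\rho$. Otherwise some of them would have total capacity in $(\rho,2\rho]$ and total flow above $\kappa\rho=\eps$, contrary to $(*)$. By $(*)$ again, their total flow is at most $\eps$. So all overloaded edges together carry $O(h\eps)$.

On the edges with both ends in $D$, replace $f$ by $g$, or by zero if the edge is overloaded. The new flow is feasible and leaves $\nu$ unchanged outside $D$. On $D$ it leaves a residual of norm at most $O(h\eps)+2\kappa\,\partial_TD=O(h\eps)$. The minimality of $f$ gives $|\nu|(D)=O(h\eps)$.
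\end{proof}

\subsection{Proof of Theorem \ref{reduce}}

Apply Lemma~\ref{lift} to each $\theta_j$ to get $\mu_j$ and $\nu_j$. We build a graph $H$ on $N$ and the ground. Keep the forest edges inside $N$ that $Q$ does not cut, with capacities $\kappa c_b$. Join each node $v$ to the ground with capacity $g(v)$, equal to $\sum_j|\nu_j(v)|$ plus $\kappa$ times the capacity of the other edges of $T$ at $v$. Then $\partial_HY$ bounds both $\partial_GY$ and $|\mu_j(Y)|$, and $\partial_HD=O(dh\eps)$ for $D\in\mathcal D$.

It remains to replace $H$ by a forest. In the forest of $H$ define
\[ a(b)=g(b)+\sum_{b'\text{ child of }b}\min\{\kappa c_{b'},a(b')\}.\]
This is the minimum cut between $b$ and the ground within the subtree of $b$. Hence, for any set $Y$, the sum of $a(b)$ over the nodes of $Y$ at one depth is at most $\partial_HY$.

Detach $b$ from its parent whenever $\kappa c_b\le a(b)$. Let $\beta_b$ be the $H$-boundary of the resulting subtree of $b$. Then $\beta_b\le2a(b)$ for roots and $\beta_b\le2\kappa c_b$ for the other nodes. The indicator of $Y$ is a signed sum of the subtrees whose top edges it cuts, and so
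\[ \partial_HY\le\beta(Y)\le O(h)\,\partial_HY .\]

Every node lies in some member of $\mathcal D$. Thus every $\beta_b$, and every $\beta(D)$ with $D\in\mathcal D$, is $O(d^6h^2\rho)$. Let $N_i=N\cap V_i$, and let $D^*$ be the part of $S^*\sd Q$ outside the reservoir. Then $\partial_G(Q\sd D^*)\le2+2\rho|R|\le3$. Summing over the $O(B/\rho)$ classes gives $\beta(D^*)=O(d^6h^2B)$, a bound that does not depend on $\rho$. Take $L$ to be a large multiple of $d^6h^2B$, and take $\rho=\sigma/L$. This gives a normal instance.

If $E$ is a solution, then $\|\theta_jw(E)\|\le1/L$ for all $j$. Lemma~\ref{absorb} gives $F$ with $w(F)=-w(E)$, and dynamic programming finds it. The set $Q\sd E\sd F$ has weight $k$ and cost $O(\alpha)$. \hfill$\Box$

\section{Max Flow, Contractions, and Sets of Tiny Boundary}\label{sec:oracle}

Here we work in a graph on $N$ and the ground, with a signed measure $\psi$ on $N$. Suppose that some unknown set has a large ratio $\psi/\partial$. We show how to find either a set of tiny boundary with ratio above $1$, or a short list of measures, one of which is concentrated on the unknown set.

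\begin{theorem}\label{oracle}
For every constant $C_0$ there is $A_1=O(\alpha)$ with the following property. Let $K\ge\log^2n$ and $1/\sigma$ be polylogarithmic, and let $K^{15}\sigma\le\tau\le1$. Suppose that $N$ carries a forest of height less than $K$, and that:
\begin{itemize}
\item[(i)] $\beta_b\le\sigma$ for all $b$, and $\partial Y\le\beta(Y)\le K\partial Y$ for all $Y$;
\item[(ii)] $\psi(Y)\le K(\partial Y+\sigma)$ whenever $Y$ lies in one tree;
\item[(iii)] some unknown $D$ has $\partial D\le C_0$ and $\psi(D)\ge A_1$, and satisfies $\beta(D\cap T_z)\le\sigma$ and $\psi(D\cap T_z)\ge-\sigma$ for all $z$.
\end{itemize}
Then in time $\exp(e^{O(s)})$, with probability at least $1/2$, we can find one of the following:
\begin{itemize}
\item a set $P$ with $\psi(P)>\partial P$ and $\partial P\le\tau$;
\item at most $|N|$ probability measures $\nu$ with $\nu(T_b)\le32\beta_b/\tau$ for all $b$, one of which has $\nu(D)\ge0.9$.
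\end{itemize}
\end{theorem}

\subsection{Technical Preliminaries}

\begin{lemma}\label{flow}
Given $X\subseteq N$ and $\kappa>0$, one can compute a set $U\subseteq X$ maximizing $\psi-\kappa\partial$, and a measure $\pi_0$ on $U$, such that
\[ (\psi-\kappa\partial)(Y)\le\pi_0(Y)\quad(Y\subseteq X),\qquad
|\psi(Y)-\kappa c(Y,\bar U)-\pi_0(Y)|\le\kappa\,\partial_UY\quad(Y\subseteq U).\]
In particular, $\pi_0(Y)\le(\psi-\kappa\partial)(Y\cap U)+2\kappa\,\partial Y$ for every $Y$.
\end{lemma}

\begin{proof}
On $X$, treat positive values of $\psi$ as supplies and negative values as demands. Vertices outside $X$ are unlimited sinks. Compute a maximum flow with capacities $\kappa c$. Let $\pi_0$ be the unrouted supply, and let $U$ be the source side of a minimum cut. The demands in $U$ and the edges leaving $U$ are saturated. The inequalities follow from conservation of flow, and they show that $U$ is a maximizer.
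\end{proof}

Call $Y$ {\em $M$-tame} if $\partial Y\le M$ and $(\psi-3\partial)(Y')\le M$ for all $Y'\subseteq Y$.

\begin{lemma}\label{search}
There is $A_0=O(\alpha)$ with the following property. Given $X\subseteq N$ and $M,\tau$ with $M/\tau$ at most polylogarithmic, in time $\exp(e^{O(s)})$ we can find one of the following:
\begin{itemize}
\item a set $P\subseteq X$ with $\psi(P)>2\partial P$ and $\partial P\le\tau$;
\item a measure $\pi$, and disjoint sets $W_l$ with $\tau/2<\pi(W_l)\le12M$, such that every $M$-tame $Y\subseteq X$ with $\psi(Y)>A_0\partial Y$ contains a $0.9$ fraction of the measure of some $W_l$.
\end{itemize}
In the second case, every set $Y$ satisfies
\begin{equation}\label{pibound}
\pi(Y)\le8\,\partial Y+\max_{Y'\subseteq Y}(\psi-3\partial)(Y').
\end{equation}
In particular, if $\tau=24M$ and no $P$ is found, every $M$-tame $Y\subseteq X$ has $\psi(Y)\le A_0\partial Y$.
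\end{lemma}

\begin{proof}
Apply Lemma~\ref{flow} with $\kappa=4$, and define $\pi(v)=\pi_0(v)+c(v,\bar U)$ on $U$. This measure satisfies \eqref{pibound}. For $P\subseteq U$ we have
\[ (\psi-2\partial)(P)\ge\pi(P)-6\,\partial_UP,\qquad \partial P\le\pi(P)+\partial_UP .\]
Call a set {\em small} if its measure is at most $\tau/2$. It suffices to find a small $P$ with $\pi(P)>6\partial_UP$.

We partition $U$ by peeling. Let $g=O(\log\log n)$ be a positive integer with $(2/3)^{g-1}12M\le\tau/2$. A set $S\subseteq W$ is {\em sparse} if $\partial_WS<\phi\,\pi(S)$, where $\phi=1/100$ when $S$ is small and $\phi=1/(100g)$ otherwise.

Start with $W=U$, and apply Theorem~\ref{dich} to the graph induced on $W$, with size bound $9M$. If the set returned is sparse, replace it by a subset maximizing $\phi\pi-\partial_W$, for the same $\phi$. Remove that subset from $W$, and repeat until no sparse set is returned.

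Peel every removed set in the same way. For these sets, the size bound is half the measure of the current remainder, and we also stop when the remainder is small. There are at most $g$ generations of removed sets.

The final parts are the remainder $W_0$ of $U$, the small parts, and the other remainders $W_l$. A set of type (b) in Theorem~\ref{dich} is small, and $g=O(\alpha)$. So when peeling fails in $W$, every $S\subseteq W$ within the size bound has $\pi(S)\le O(\alpha)\partial_WS$.

By a minimum cut computation, search each small part for a subset with $\pi>6\partial_U$. Suppose that there is none. Suppose also that an $M$-tame $Y$ with $\psi(Y)>A_0\partial Y$ contains less than $0.9$ of each $W_l$. Then $(A_0-4)\partial Y<\pi(Y)\le9M$. The expansion of $W_0$ and of the $W_l$ shows that together they contain measure at most $O(\alpha)\partial Y$ of $Y$. For a suitable $A_0$, at least half of the measure of $Y$ lies in small parts.

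When $S$ is removed from $W$, comparing $S$ with $S\setminus Y$ gives
\[ c(Y\cap S,W\setminus S)\le\phi\,\pi(Y\cap S)+c(Y\cap S,S\setminus Y).\]
The sets of one generation are disjoint. So are all the sets removed as small sets, since they are not peeled further. Summing, the edges inside $Y\cap U$ between different parts have capacity at most $\pi(Y)/50+g\,\partial Y$. Therefore
\[ \sum_{\text{small parts }S}(\pi-6\partial_U)(Y\cap S)\ge\Big(\frac12-\frac6{25}\Big)\pi(Y)-6(2g+1)\partial Y>0 ,\]
which is a contradiction.
\end{proof}

We next choose a set to contract so that rounding a cut to it tends to make the cut cheaper. The construction is a randomized form of the flow-based trimming in \cite{SW}.

\begin{lemma}\label{trim}
Let $z\in X\subseteq N$, let $\pi$ be a measure on $X\setminus\{z\}$, and let $0<\zeta<1$. In polynomial time one can sample $W$, with $z\in W\subseteq X$, such that $\partial W\le\partial X/\zeta$ and $\pi(X\setminus W)\le\partial X/\zeta^2$. Moreover, for any vertex set $Y$ not containing $z$, the quantities $\IN=c(Y\cap W,W\setminus Y)$ and $\OUT=c(Y\cap W,\bar W)$ satisfy
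\[ \OUT\le\IN+\zeta\pi(Y),\qquad
\E\,\OUT\le\tfrac12\E\,\IN+\zeta\big(\pi(Y)+\partial_X(Y\cap X)\big).\]
\end{lemma}

\begin{proof}
We maintain a set $W$ and an inflow on each edge entering it. The state is {\em $\theta$-feasible} if the inflow can be routed within $W$, with capacities $\theta c$, when $z$ absorbs any amount and each other vertex $v$ absorbs at most $\zeta^2\pi(v)$.

Start with $W=X$ and inflow $c_e$ on each entering edge. Compute a maximum flow for $\theta=1$, and delete the source side of a minimum cut. The new entering edges are saturated, and we keep their flow as inflow. The state is now $1$-feasible.

Decrease $\theta$ to $\zeta$. Whenever feasibility is about to fail, there is a nonempty tight set $S\subseteq W\setminus\{z\}$. In any feasible routing, the sinks of $S$ are full and each edge from $S$ to $W\setminus S$ carries $\theta c_e$. Fix such a routing on the edges incident to $S$, delete $S$, and continue. At $\theta=\zeta$, fix a routing on the remaining edges.

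Let $W_\theta$ be the set at the moment when the parameter first reaches $\theta$, after the initial deletion. Every edge entering $W_\theta$ carries at least $\theta c_e$ inward. The total inflow starts at $\partial X$ and drops by at least $\zeta^2\pi(S)$ when $S$ is deleted. This proves the first two bounds for every $W_\theta$.

For an edge $e$ inside $W_1$, let $t_e$ be the parameter value at which its flow was fixed. This flow is at most $t_ec_e$, and $e$ lies inside $W_\theta$ exactly when $\theta\ge t_e$. Conservation of flow on $Y\cap W_\theta$ gives
\[ \theta\cdot\OUT\le\sum_{e\text{ counted in }\IN}t_ec_e+\zeta^2\pi(Y).\]
This proves the pointwise bound. Now choose $\theta\in[\zeta,1]$ with $\P[\theta\ge t]=\zeta/t$ for $t\in[\zeta,1]$. Then
\[ \E\Big[\frac t\theta\,1_{\theta\ge t}\Big]=\frac\zeta{2t}+\frac{t\zeta}2\le\frac12\P[\theta\ge t]+\zeta ,\]
which proves the bound in expectation.
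\end{proof}

\subsection{Proof of Theorem \ref{oracle}}

We process the nodes from the leaves upward. At a node $z$, we merge some nodes of $T_z$ into $z$. A merged node stays in the forest, but it becomes isolated in the graph and has $\psi$-value zero. For a set $Y$, let $\hat Y$ be the set of original nodes currently represented by nodes of $Y$. In the current graph, the boundary of $Y$ is $\partial'Y=\partial\hat Y$ and its value is $\psi'(Y)=\psi(\hat Y)$. To {\em output} $P$ means to stop and return $\hat P$.

Let $Y^z$ be the set of nodes of $T_z$ that $Y$ separates from $z$, and put $\beta_z(Y)=\beta(Y^z)$. The set $Y^z$ is covered by disjoint subtrees $T_b\subsetneq T_z$ with $\sum\beta_b\le\beta_z(Y)$. Also $\sum_z\beta_z(Y)\le K\beta(Y)$.

Put $\kappa_z=3-\operatorname{depth}(z)/K$ and $\zeta=K^{-3}$. We maintain two invariants:
\begin{itemize}
\item[(I1)] $\partial'Y\le2\beta(Y)$ for all $Y$;
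\item[(I2)] if $b$ has been processed, then $\psi'(Y)\le\kappa_b\partial'Y$ for all $Y\subseteq T_b$.
\end{itemize}
Later merges preserve (I2). If $Y$ is covered by disjoint processed subtrees with $\sum\beta_b\le x$, the invariants give
\begin{equation}\label{cover}
\psi'(Y)\le3\sum_b\partial'(Y\cap T_b)\le3\,\partial'Y+6x .
\end{equation}

\paragraph{Processing a node $z$.} All the lemmas are applied in the current graph.
\begin{enumerate}
\item Apply Lemma~\ref{search} to $\psi'$ on $T_z\setminus\{z\}$, with $M=6\sigma$ and boundary bound $24M$. If it finds a set, output that set.

\item Find $Z\subseteq T_z$ containing $z$ that maximizes $\psi'(Z)-4K\beta(Z)$. Call $z$ {\em open} if the maximum is at least $-K^4\sigma$. If $z$ is not open, put $X=T_z$ and go to step 4.

\item Start with $X=Z$. Repeatedly apply Lemma~\ref{search} to $-\psi'$ on $X\setminus\{z\}$, with $M=K^5\sigma$ and boundary bound $24M$, and delete from $X$ the set that it finds. Stop when it finds none. If at any point $\psi'(X)>\partial'X$, output $X$.

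\item Apply Lemma~\ref{flow} to $\psi'$ on $T_z\setminus\{z\}$, with $\kappa=\kappa_z-1/(2K)$, and call the resulting measure $\pi$. Sample $W\subseteq X$ by Lemma~\ref{trim}, using the restriction of $\pi$ to $X$. Merge $W$ into $z$.

\item Maximize $\psi'-\kappa_z\partial'$ over the subsets of $T_z$. If the maximum is positive, output a maximizer. Otherwise (I2) holds at $z$.
\end{enumerate}

After all nodes are processed, apply Lemma~\ref{search} to $\psi'$ on $N$, with $M=K^2$ and boundary bound $\tau$. If it finds a set, output that set. Otherwise return the normalized restrictions of its measure to the sets $W_l$. By \eqref{pibound} and the invariants, this measure gives $T_b$ mass at most $16\beta_b$. So each returned $\nu$ has $\nu(T_b)\le32\beta_b/\tau$.

\paragraph{The first invariant.} In step 4, every proper descendant $b$ of $z$ has $\kappa_b<\kappa$. Lemma~\ref{flow} therefore gives $\pi(T_b)\le2\kappa\partial'T_b\le12\beta_b$, and so
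\begin{equation}\label{minor}
\pi(Y^z)\le12\beta_z(Y)\qquad\text{for all }Y.
\end{equation}
Apply Lemma~\ref{trim} to the side of the cut $Y$ that does not contain $z$. The merge increases $\partial'Y$ by at most $\OUT-\IN\le12\zeta\beta_z(Y)$. The total increase over all nodes is at most $12\zeta K\beta(Y)\le\beta(Y)$, which proves (I1).

\paragraph{Output sets have tiny boundary.} This is immediate for step 1. If $z$ is open, then (ii) and (I1) give $\beta(Z)\le K^3\sigma$, and also $\psi'(Z)\ge-K^4\sigma$. Deleting $P$ in step 3 raises $(\psi'-\partial')(X)$ by more than $\partial'P$. So the deleted sets have total boundary at most $\partial'Z-\psi'(Z)+24K^5\sigma$. It follows that $\partial'X\le K^6\sigma$ throughout. This bound also holds when $z$ is not open.

In step 4, applying \eqref{minor} to $\hat X$ gives $\pi(T_z\setminus X)\le12K\partial'X$. Lemma~\ref{trim} gives $\pi(X\setminus W)\le K^{12}\sigma$ and $\partial\hat W\le K^9\sigma$. After the merge, Lemma~\ref{flow} and (ii) show that every $Y\subseteq T_z$ has
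\[ (\psi'-\kappa\partial')(Y)\le\pi(T_z\setminus W)+K(\partial\hat W+\sigma)+3\,\partial\hat W\le K^{13}\sigma .\]
Since $\kappa_z-\kappa=1/(2K)$, a set output in step 5 has boundary at most $2K^{14}\sigma\le\tau$.

\paragraph{The loss in one merge.} Let $Y=D^z\cap W$, and let $\IN_z,\OUT_z$ be the corresponding quantities of Lemma~\ref{trim}. Just before the merge, $\IN_z\le\partial'D^z\le2\beta_z(D)$, and so
\[ \partial'Y=\IN_z+\OUT_z\le5\beta_z(D)\le5\sigma .\]
We claim, by induction, that the merge lowers $\psi'(D)$ by at most $A_0(\IN_z+\OUT_z)$.

If $z\notin D$, the loss is $\psi'(Y)$. The set $Y$ is $6\sigma$-tame by \eqref{cover}, so the claim follows from the failure of step 1.

If $z\in D$, the loss is $-\psi'(Y)$. By (iii) and the induction hypothesis, $\psi'(D\cap T_z)\ge-\sigma-5A_0K\sigma$. Thus $z$ is open, and $Y\subseteq X\subseteq Z$. By (ii),
\[ -\psi'(Y)=\psi'(Z\setminus Y)-\psi'(Z)\le4K^4\sigma .\]
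For $Y'\subseteq Y$, applying \eqref{cover} to $Y\setminus Y'$ gives
\[ -\psi'(Y')-3\,\partial'Y'\le-\psi'(Y)+3\,\partial'Y+6\sigma\le K^5\sigma .\]
So $Y$ is $K^5\sigma$-tame for $-\psi'$. The claim follows from the last, failed search of step 3.

\paragraph{The total loss.} Each merge lowers $\partial'D$ by at least $\IN_z-\OUT_z$. Hence $\sum_z(\IN_z-\OUT_z)\le C_0$, where the sum is over the merges performed. Conditioned on the past, Lemma~\ref{trim} gives
\[ \E(\IN_z-\OUT_z)\ge\tfrac12\E\,\IN_z-14\zeta\beta_z(D).\]
The error terms add up to at most $14\zeta K^2C_0\le1$. Therefore $\E\sum_z\IN_z\le2C_0+2$. With probability at least $1/2$, we have $\sum_z(\IN_z+\OUT_z)\le8C_0+9$.

Take $A_1=(9C_0+11)A_0$. Suppose that this event holds and that we reach the final search. Then $\partial'D\le C_0+1$ and $\psi'(D)>A_0\partial'D$. The set $D$ is $K^2$-tame by \eqref{cover}, since $\beta(D)\le KC_0$. Lemma~\ref{search} now gives one of the two outcomes. \hfill$\Box$

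\section{Solving a Normal Instance}\label{sec:solve}

Together with Theorem~\ref{reduce}, the next result proves Theorem~\ref{main}.

\begin{theorem}\label{solve}
A normal instance with $\log^2n\le L\le(\log n)^{O(1)}$ and $\sigma=L^{-1000}$ can be solved with high probability in time $\exp(e^{O(s)})$.
\end{theorem}

The algorithm works in rounds. Each round chooses a base set $E_0$, and then either modifies it into a solution or learns something about $D^*$.

\subsection{The Base Set}

Extend each $x\in[0,1]^N$ by zero outside $N$. Let $\nabla_bx$ be its value at $b$ minus its value at the other end of the top edge. Put $\tilde x_v=1-x_v$ for $v\in Q$, and $\tilde x_v=x_v$ otherwise. Consider the constraints
\[ \sum_{e=uv\in G}c_e|\tilde x_u-\tilde x_v|\le3,\qquad
\sum_b\beta_b|\nabla_bx|\le L,\qquad
\sum_{b\in N_i}\beta_b|\nabla_bx|\le\sigma\quad\text{for all }i ,\]
together with the constraints learned so far. The vector $1_{D^*}$ will always satisfy them. Let $x$ minimize $\mathcal E(x)=\sum_b\beta_b(\nabla_bx)^2$ subject to these constraints. Then $\mathcal E(x)\le L$.

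\begin{lemma}\label{base}
One can find $E_0\subseteq N$ with $|x_v-1_{E_0}(v)|\le4/5$ for all $v$, and with
\[ \partial_G(Q\sd E_0)=O(1),\qquad \beta(E_0)\le6L,\qquad \beta(E_0\cap N_i)\le L\sigma\quad\text{for all }i.\]
\end{lemma}

\begin{proof}
Define $E_0$ by $Q\sd E_0=\{\tilde x>\theta\}$. Each tree lies on one side of $Q$, so by averaging some $\theta\in[1/3,2/3]$ gives cost at most $18$ and $\beta(E_0)\le6L$.

At most $6/\sigma$ classes violate the last bound. For each of them choose $a\in[1/5,1/3)$ and $a'\in(2/3,4/5]$ such that the sets $\{x>a\}$ and $\{x>a'\}$, restricted to the class, have $\beta$-boundary at most $8\sigma$. Remove $Y=N_i\cap\{a<x\le a'\}$ from $E_0$. In this class, $E_0$ becomes $\{x>a'\}$. The cost increases by at most $\beta(Y\cap Q)+\beta(Y\setminus Q)=\beta(Y)\le16\sigma$.
\end{proof}

Put $D=E_0\sd D^*$. A round that does not produce a solution will produce a polynomial-size list of probability measures $\nu$, with $\nu(T_b)\le\kappa\beta_b$ for a fixed polylogarithmic $\kappa$. One of them will have $\nu(D)\ge0.9$. We guess which one, and add the linear constraint
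\[ \sum_v\nu(v)\,|x_v-1_{E_0}(v)|\ge0.9 .\]

The usual energy increment argument bounds the number of rounds. Let $x'$ be the new minimizer. The old one violates the new constraint by at least $0.1$, and so
\[ 0.1\le\sum_v\nu(v)|x'_v-x_v|\le\sum_b\nu(T_b)\,|\nabla_b(x'-x)|\le\sqrt{L\kappa\,\mathcal E(x'-x)} .\]
The minimality of $x$ gives $\mathcal E(x')\ge\mathcal E(x)+\mathcal E(x'-x)$. There are therefore $O(L^2\kappa)$ rounds, and quasi-polynomially many sequences of guesses.

\subsection{A Linear Program}

Put $\delta=L^{-45}$. A {\em piece} is a set $P\subseteq N$ with $\beta(P)\le\delta^2$. Let $\tilde\mu_j$ be $\mu_j$ with its sign reversed on $E_0$, and let $m_j=-\mu_j(E_0)$. Then
\[ \mu_j(E_0\sd Y)=\tilde\mu_j(Y)-m_j,\qquad \tilde\mu_j(D)=m_j,\qquad |m_j|\le6L .\]
Consider the following program, with a variable $r_P\ge0$ for each piece:
\begin{equation}\label{lp}
\begin{array}{lll}
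\text{minimize}&t\\
\text{subject to}&\sum_{P\ni v}r_P\le1&\forall v\\
&\sum_Pr_P\,\partial_GP\le t\\
&\sum_Pr_P\,\beta(P)\le tL\\
&\sum_Pr_P\,\beta(P\cap N_i)\le t\delta&\forall i\\
&\big|\sum_Pr_P\,\tilde\mu_j(P)-m_j\big|\le t\delta&\forall j .
\end{array}
\end{equation}

\begin{lemma}\label{lpsolve}
With high probability, we find either a solution of \eqref{lp} with $t=O(\alpha)$ and polynomial support, or a list of measures as described above.
\end{lemma}

\begin{proof}
The dual has variables $\lambda_j$, a measure $p$ on $N$, and nonnegative variables $a_G,a_0,a_i$. It maximizes $\sum_j\lambda_jm_j-p(N)$ subject to $a_G+a_0+\sum_ia_i+\delta\|\lambda\|_1\le1$ and
\[ \psi(P)\le a_G\,\partial_GP+\frac{a_0}L\beta(P)+\sum_i\frac{a_i}\delta\beta(P\cap N_i)\qquad\text{for every piece }P,\]
where $\psi=\sum_j\lambda_j\tilde\mu_j-p$.

Run the ellipsoid method on the dual, with the added constraint that the objective is at least $A_1+1$. If we can separate every point queried, we obtain polynomially many pieces on which \eqref{lp} has value at most $A_1+1$ \cite{GLS}. So consider a point that satisfies all constraints except possibly those for pieces.

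Form a graph $\Gamma$ from $G$ by merging the vertices outside $N$ into the ground, and by adding the forest with capacities $(1/L+a_i/\delta)\beta_b$ in class $i$. Then $\beta/L\le\partial_\Gamma\le3\beta/\delta$. By \eqref{promise} and Lemma~\ref{base}, we have $\beta(D\cap N_i)\le2L\sigma$ and $\partial_\Gamma D=O(1)$. The bound on the objective gives $\psi(D)\ge A_1+1$ and $p(N)\le6L/\delta$. For $Y\subseteq N_i$,
\begin{equation}\label{psib}
\Big|\sum_j\lambda_j\tilde\mu_j(Y)\Big|\le\frac{\beta(Y\cap E_0)+\beta(Y\setminus E_0)}\delta\le\frac{2\beta(Y)+2L\sigma}\delta .
\end{equation}

Put $K=L^{50}$. For the analysis, delete from $D$ every class with $p(D\cap N_i)>K^2\sigma$. There are at most $6L/(\delta K^2\sigma)$ such classes. Each deletion raises $\partial_\Gamma D$ and lowers $\psi(D)$ by at most $O(L\sigma/\delta)$, so each total loss is at most $1$.

The hypotheses of Theorem~\ref{oracle} now hold in $\Gamma$, with forest capacities $3\beta_b/\delta$, with $2K^2\sigma$ in place of $\sigma$, and with $\tau=\delta^2/L$. Here (ii) and the last condition of (iii) follow from \eqref{psib}.

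A set returned by the theorem is a piece whose dual constraint is violated. If $n$ independent runs return no such set, we end the round with the union of their lists. The probability that no set is returned and no list contains a measure with $\nu(D)\ge0.9$ is at most $2^{-n}$.
\end{proof}

\subsection{Rounding the Linear Program}

Take a solution of \eqref{lp} with $t=O(\alpha)\le L$. Put $\eta=L^{-4}$, and multiply every $r_P$ by $1-\eta$. Then $y=\sum_Pr_P1_P$ satisfies $y\le1-\eta$ and $|\sum_v\tilde\mu_j(v)y_v-m_j|=O(L^{-3})$.

Let $\xi_b$ be the sum of $r_P$ over the pieces that cut the top edge of $b$, plus $1$ if $E_0$ cuts that edge. Put $\xi(Y)=\sum_{b\in Y}\beta_b\xi_b$. Then
\[ \xi(N_i)\le2L\delta,\qquad \sum_Pr_P\,\xi(P)\le\xi(N)=O(L^2).\]
Split every piece with $\xi(P)>\delta$ into its intersections with the classes. This changes neither $y$ nor $\xi$. The split pieces have total rate $O(L^2/\delta)$, and the parts of each have total $G$-boundary at most $\delta^2$. So now $\sum_Pr_P\partial_GP\le t+1$, and every piece has $\xi(P)\le2L\delta$.

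We sample as follows, resolving overlaps by random priorities as in \cite{KT}. Put $\Lambda=\eta^{-3}$. Each piece $P$ arrives a Poisson number of times with mean $\Lambda r_P$, independently of the others. Each arrival gets a priority and a mark, independent and uniform in $[0,1]$. Let $n_v$ be the number of arrivals that contain $v$. Put $v$ in $Y$ if $n_v>0$ and the arrival of highest priority containing $v$ has mark less than $n_v/\Lambda$. We output $E=E_0\sd Y$.

\paragraph{Cost.} Fix an edge of $G$. Suppose that $n_0$ arrivals contain both of its ends and $n_1$ contain exactly one. If the highest priority among these belongs to the first group, the edge is cut with probability at most $n_1/\Lambda$. The other case has probability $n_1/(n_0+n_1)$, and then each end is in $Y$ with probability at most $(n_0+n_1)/\Lambda$. In all, the edge is cut with probability at most $3n_1/\Lambda$. Hence $\E\,\partial_GY\le3(t+1)$.

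\paragraph{Bias.} We have $\P[v\in Y]=g(y_v)$, where $g(y)=\E\min\{1,\mathrm{Poi}(\Lambda y)/\Lambda\}$. For $y\le1-\eta$, Chebyshev's inequality gives
\[ g'(y)=\P[\mathrm{Poi}(\Lambda y)<\Lambda]\in[1-\eta,1].\]
Let $f$ be $g(y)-y$ with its sign reversed on $E_0$. Then $|\nabla_bf|\le2\eta\xi_b$. Since $|\mu_j(T_b)|\le\beta_b$,
\[ \Big|\sum_v\mu_j(v)f_v\Big|=\Big|\sum_b\mu_j(T_b)\nabla_bf\Big|\le2\eta\,\xi(N)=O(L^{-2}).\]
Consequently $|\E\mu_j(E)|=O(L^{-2})$.

\paragraph{Variance.} Let $\Delta_P$ be the change in $\mu_j(E)$ caused by one additional arrival of $P$, with a random priority and mark. The Poincar\'e inequality for Poisson processes \cite[Theorem 18.7]{LP} states that
\[ \operatorname{Var}\mu_j(E)\le\sum_P\Lambda r_P\,\E\Delta_P^2 .\]
The additional arrival changes $E$ only inside $P$. Both before and after it, an edge cut by $E\cap P$ is either cut by $P$, or lies inside $P$ and is cut by $E_0$ or by an original arrival. So
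\[ |\Delta_P|\le2\big(\beta(P)+\xi(P)+R_P\big),\]
where $R_P$ adds up, over the original arrivals, the capacity that they cut among the top edges of nodes of $P$. The mean of $R_P$ is at most $\Lambda\xi(P)$, and its variance is at most $\delta^2\Lambda\xi(P)$. Thus $\E\Delta_P^2\le O(\Lambda^2L\delta)\,(\beta(P)+\xi(P))$, and
\[ \operatorname{Var}\mu_j(E)=O(\Lambda^3L^3\delta)=O(L^{-6}).\]

By Chebyshev's inequality, all the bounds $|\mu_j(E)|\le1/L$ hold with probability $1-O(L^{-3})$. By Markov's inequality, $\partial_G(Q\sd E)=O(\alpha)$ with probability at least $1/2$. Both conditions can be checked, so we repeat the sampling until they hold. This completes the proofs of Theorems~\ref{solve} and~\ref{main}. \hfill$\Box$

\end{document}
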